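\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,stmaryrd,hyperref}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\En}{\mathbb E^\alpha}
\newcommand{\cH}{\mathcal H}
\newcommand{\ar}{\mathfrak a}
\newcommand{\ee}{\mathsf e}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\cur}[1]{\llbracket #1\rrbracket}
\newcommand{\step}[1]{\par\smallskip\noindent{\bf #1}}
\DeclareMathOperator{\spt}{spt}

\title[Fractal irrigation basins]{Optimal irrigation networks have fractal basins\\ in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

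\begin{abstract}
An optimal Gilbert--Steiner network which irrigates a region of $\R^d$ from one source divides the region into basins. Morel conjectured that the boundaries between basins have non-integer dimension. Pegon, Santambrogio and Xia predicted the same for the boundary of the set of given volume which is cheapest to irrigate. We prove both statements for every exponent $\alpha\in(1-1/d,1)$, provided that $d$ exceeds an absolute constant: every open piece of these boundaries has Hausdorff dimension strictly between $d-1$ and $d$. The proof uses the landscape function as an approximate calibration, to show that the boundary cannot be nearly flat at any small scale.
\end{abstract}

\maketitle

\section{Introduction}

The Gilbert--Steiner problem asks for the cheapest network carrying one distribution of mass onto another, when a flow of intensity $\theta$ costs $\theta^\alpha$ per unit length, with $0<\alpha<1$. It goes back to \cite{Gil}, and its continuous versions were introduced in \cite{Xia1,MSM}; the standard reference is \cite{BCM}. We consider the irrigation problem, in which the mass leaves from one point of $\R^d$ and is spread uniformly over a region. This can be done at finite cost exactly when $\alpha>1-1/d$, that is, when
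\[
\beta:=1-d(1-\alpha)
\]
is positive.

Optimal networks look fractal, but they are $1$-rectifiable, and their branches even have curvature of finite total mass \cite{MS}. Sets of non-integer dimension must therefore be sought elsewhere, and two candidates have been proposed. The first is the boundary of a \emph{basin}, the region fed through a given point of the network. Its fractality is a conjecture of J.-M.~Morel, recorded in \cite{PSX} (see also \cite{PP}). The second is the boundary of an \emph{optimal shape}, or unit ball of branched transport, which is a set of given volume with the least irrigation cost. Pegon, Santambrogio and Xia \cite{PSX} proved that this boundary has dimension at most $d-\beta$. They conjectured that the dimension is not an integer, and more precisely that it equals $d-\beta$.

Some evidence of fractal behaviour is known. Brancolini and Solimini \cite{BS2} counted the side branches of a given length along a branch. Devillanova and Solimini \cite{DS} proved lower bounds for the oscillation of the landscape function, and showed that $d-\beta$ is the only possible Minkowski dimension for its generic level sets. These results do not apply to the two boundaries above. For them, as far as we know, no lower bound better than the trivial $d-1$ was available for any $d$ and $\alpha$.

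We prove that both boundaries are fractal in high dimension. Theorem \ref{thm:main} states that \emph{there is an absolute constant $d_0$ such that, for all $d\ge d_0$ and all $\alpha\in(1-1/d,1)$, there is $\delta=\delta(d,\alpha)>0$ with}
\begin{equation}\label{eq:main}
d-1+\delta\ \le\ \dim_H(\partial E\cap V)\ \le\ d-\beta .
\end{equation}
Here $E$ is any basin or any optimal shape, and $V$ is any open set which meets $\partial E$ and, in the case of a basin, lies inside the irrigated region. We do not compute $d_0$. The argument does not reach $d=2$ or $d=3$, and it does not determine the exact dimension.

Our starting point is the work of Marchese and Massaccesi \cite{MM}. They used a calibration to prove the optimality of a self-similar tree, placed in $\ell^2$ to take advantage of the many orthogonal directions. For the Lebesgue measure, no calibration and no explicit minimizer are known. However, Santambrogio's landscape function $z$, which is the marginal cost of delivering mass to a point \cite{San}, calibrates every optimal network up to the factor $\alpha$, against the competitors that we need. Since $\alpha>1-1/d$, in high dimension this forces any substantial portion of the flow to be almost optimal on its own.

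Here is the idea of the proof. Suppose that a basin fills a half-space. We can slide it along its flat wall at a quadratic cost, whereas a mismatch of $z$ across the wall would yield a gain of lower order. Hence $z$ is essentially constant on the wall. It follows that the mass delivered near the wall approaches it transversally, along thinner and thinner branches. Take a subtree which feeds a layer along the wall. Compress it in a slab close to the wall, where transport is expensive, and restore the missing length at its root, where transport is cheap. This saves a fraction of order $1-\beta$ of its cost. The approximate calibration only allows a saving of order $(1-\beta)/d$. Thus the boundary is never nearly flat, and this forces its dimension to exceed $d-1$.

The paper is organized as follows.

In \S\ref{sec:not} we recall the known results that we use, and we construct some networks with bounds independent of $d$.

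In \S\ref{sec:cal} we state the approximate calibration inequality. We deduce estimates for $z$ and for the large branches, as well as the upper bound in \eqref{eq:main} for basins, in every dimension.

In \S\ref{sec:flat} we study sequences of minimizers whose boundaries become flat, and we carry out the sliding argument.

In \S\ref{sec:comp} we construct the compressed competitor, which shows that such sequences do not exist when $d$ is large.

In \S\ref{sec:dim} we pass from the absence of flat pieces to the lower bound in \eqref{eq:main}.

\section{Notation and Preliminaries}\label{sec:not}

\subsection*{Conventions}
Throughout, $d\ge2$, $\alpha\in(1-1/d,1)$ and $b:=1-\beta=d(1-\alpha)\in(0,1)$. In particular $\alpha>1/2$. The letters $C,c$ denote positive \emph{absolute} constants, independent of both $d$ and $\alpha$. They may change from line to line unless they are numbered. Constants with a star, such as $C_*$, may depend on $d$ and $\alpha$. We often use
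\begin{equation}\label{eq:bern}
t^s\le 1-s+st\qquad(t\ge0,\ 0<s\le 1),
\end{equation}
which gives $t^\beta\le t+b$ and, for $b\le1/2$, $t^{2b}\le1+2bt$.

We write $x=(x',x_d)$ and $W:=\{x_d=0\}$. The balls of radius $r$ about the origin in $\R^d$ and $\R^{d-1}$ are $B_r$ and $D_r$. Let $\ar$ be the multiple of the Lebesgue measure on $\R^{d-1}$ such that
\[
\ar(D_{\sqrt b\,r})=r^{d-1},\qquad\text{and let}\qquad\lambda:=\ar\otimes\mathcal L^1 .
\]
Then $\lambda$ is a multiple of the Lebesgue measure on $\R^d$, and $\lambda(B_r)\ge(r/2)^d$. Multiplying all masses by a constant preserves optimality, so we may use $\lambda$ as the volume. This choice keeps our constants bounded as $\alpha\to1$.

\subsection*{Currents and irrigation plans}
By a \emph{current} we mean a compactly supported, normal, rectifiable $1$-current $S=\cur{\Sigma,\tau,\theta}$ with real multiplicity. Its energy is $\En(S):=\int_\Sigma|\theta|^\alpha\,d\cH^1$. The energy is countably subadditive, and $\En(\Phi_\sharp S)=\int_\Sigma|\theta|^\alpha|\partial_\tau\Phi|\,d\cH^1$ if $\Phi$ is bi-Lipschitz. We usually omit $d\cH^1$. The current of a curve $\gamma$ is $\cur\gamma$, and $\sigma(x,y)$ is the segment from $x$ to $y$.

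Let $\nu$ be a finite positive measure with compact support. An \emph{irrigation plan} from $o\in\R^d$ to $\nu$ is a measure $\eta$ on unit speed curves $\gamma:[0,\ell(\gamma)]\to\R^d$ with $\gamma(0)=o$, whose endpoints are distributed according to $\nu$. Put
\[
\theta(x):=\eta\{\gamma:x\in\gamma\},\qquad Z(\gamma):=\int_0^{\ell(\gamma)}\theta(\gamma(t))^{\alpha-1}\,dt .
\]
The plan is \emph{optimal} if it minimizes $\int Z\,d\eta$. A curve $\gamma$ is \emph{good} if $Z(\gamma)<\infty$ and, for every $t<\ell(\gamma)$, $\eta$-almost every curve through $\gamma(t)$ coincides with $\gamma$ on $[0,t]$. For the following facts see \cite{BCM,Peg,San} and the summary in \cite[\S1]{PSX}.

\begin{theorem}\label{thm:known}
Optimal plans exist and have finite cost. Let $\eta$ be one of them.
\begin{itemize}
\item[(i)] Almost every curve is good and injective.
\item[(ii)] The current $T:=\int\cur\gamma\,d\eta$ has multiplicity $\theta$ and energy $\int Z\,d\eta$. It minimizes $\En$ among the currents with boundary $\nu-\|\nu\|\delta_o$.
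\item[(iii)] For a good curve $\gamma$, the value $Z(\gamma)$ depends only on its endpoint $x$. Call it $z(x)$, and set $z(x)=+\infty$ if no good curve ends at $x$. The \emph{landscape function} $z$ is lower semicontinuous.
\end{itemize}
\end{theorem}

A \emph{node} is a point $\gamma(t)$ with $\gamma$ good and $t<\ell(\gamma)$, and $\Sigma$ is the set of nodes. The arc of $\gamma$ leading to a node $q$ does not depend on $\gamma$. If $p$ lies on this arc, we say that $p$ is \emph{upstream} of $q$, that $q$ is \emph{downstream} of $p$, and that they are \emph{comparable}. The families of curves through incomparable nodes are essentially disjoint.

The \emph{scale} of a node is $\varrho:=\theta^{1/d}$. Along a good curve $\varrho$ is non-increasing and
\begin{equation}\label{eq:dz}
\frac{d}{dt}\,z(\gamma(t))=\varrho(\gamma(t))^{-b}.
\end{equation}
We write $\gamma[r]:=\gamma(\ell(\gamma)-r)$ for the point from which a length $r$ remains to be travelled. When we dilate a plan by a factor $t$, we multiply the masses by $t^d$. Optimality is then preserved, while $\varrho$ and $z$ are multiplied by $t$ and $t^\beta$.

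A node has \emph{order} $j\in\mathbb Z$ if $2^j\le\theta<2^{j+1}$. Two incomparable nodes of order $j$ cannot both be downstream of a third one of order $j$. Hence comparability is an equivalence relation on any set of nodes of the same order. We call its classes \emph{chains}.

\subsection*{Basins and optimal shapes}
\begin{definition}
Let $p$ be a node of an optimal plan. We denote by $\Sigma_p$ the set of nodes downstream of $p$, and by $\nu_p$ the distribution of the endpoints of the curves through $p$. The \emph{basin} of $p$ is $\spt\nu_p$.
\end{definition}

We study basins inside an open set $U$ on which $\nu=\lambda$. The model case is $\nu=\lambda\res U$ with $U$ bounded. The second family of sets is given by the results of \cite[\S\S2--4]{PSX}, which read as follows after scaling.

\begin{theorem}\label{thm:psx}
There is $\ee=\ee(d,\alpha)>0$ such that the least cost of irrigating from $o$ a measure $\nu\le\lambda$ of mass $M$ is $\ee M^{1+\beta/d}$. The minimum is attained. For every minimizer and every optimal plan irrigating it, $\nu=\lambda\res E$, where $E$ is compact and
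\[
E=\{z\le z^\star\},\qquad\alpha z^\star=(1+\beta/d)\,\ee M^{\beta/d}.
\]
The upper Minkowski dimension of $\partial E$ is at most $d-\beta$.
\end{theorem}

We call such a set $E$ an \emph{optimal shape}. For an optimal shape we always redefine $z:=z^\star$ outside $E$. The function $z$ remains lower semicontinuous.

\subsection*{Construction of networks}
The next lemma adapts the dyadic construction of \cite{Xia1}. We use nets instead of cubes to obtain absolute constants. Put $Q_r:=\overline D_{\sqrt b\,r}\times[r,2r]$, so that $\lambda(Q_r)=r^d$.

\begin{lemma}\label{lem:nets}
Let $\mu$ be a positive measure of mass $M$. In each of the following cases there is a current $S$ with $\partial S=\mu-M\delta_x$ which satisfies the stated bound.
\begin{itemize}
\item[(i)] If $\spt\mu\subset\overline B(x,r)$, then $\En(S)\le C\beta^{-1}rM^\alpha$.
\item[(ii)] If moreover $\mu=\sum m_i\delta_{p_i}$ and $0<\kappa\le1$, then $\En(S)\le3\kappa^{-1}rM^\alpha+\kappa r\sum m_i^\alpha$.
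\item[(iii)] If $b\le1/2$, $\mu=\lambda\res Q_r$ and $x\in Q_{4r}$, then $\En(S)\le r^{-b}\int(x_d-y_d+Cbr)\,d\mu(y)$.
\end{itemize}
\end{lemma}

\begin{proof}
By scaling, $r=M=1$. If $n$ segments share a unit mass, the sum of the $\alpha$-th powers of their masses is at most $n^{1-\alpha}=n^{b/d}$.

(i) Let $\pi_j$ be a Borel nearest point projection onto a maximal $2^{-j}$-separated subset of the ball. By comparing volumes, the pair $(\pi_j(y),\pi_{j+1}(y))$ takes at most $(C2^j)^d$ values. Send the mass destined for $y$ along the polygonal line $x,\pi_0(y),\pi_1(y),\dots$ The energy is at most $C\sum_{j\ge0}2^{-j}(C2^j)^b\le C/\beta$.

(ii) Pass through a $\kappa$-net with at most $(3/\kappa)^d$ points, and go from there straight to the points $p_i$.

(iii) Define $\pi_j$ as before, for the set $Q_1$ and the norm $|(y'/\sqrt b,y_d)|$. Use the polygonal line from $x$ through the points $\pi_j(y)+2^{3-j}e_d$, $j\ge4$. Each of its segments descends, and its horizontal displacement is at most $C\sqrt b$ times its descent. So the line has length at most $x_d-y_d+Cb$. The energy exceeds the mean length by at most
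\[
\sum_jC2^{-j}\big((C2^j)^b-1\big)\le Cb\sum_j2^{-j/2}\le Cb.\qedhere
\]
\end{proof}

\section{The landscape function as an approximate calibration}\label{sec:cal}

\subsection*{The basic inequality}
Fix an optimal plan $\eta$. Take a measure $\pi\le\eta$ and stop each curve at a measurable time. We call the distribution $\mu$ of the stopping points a \emph{removable} measure. For instance, every $\mu\le\nu$ is removable, and so is $\sum\theta(p_i)\delta_{p_i}$ if the nodes $p_i$ are incomparable.

The next statement is a form of the first variation inequality of \cite{San,PSX}.

\begin{proposition}\label{prop:cal}
Let $\mu$ be removable, $z(x)<\infty$ and $\partial S=\mu-\|\mu\|\delta_x$. Then
\begin{equation}\label{eq:cal}
\alpha\int\big(z-z(x)\big)\,d\mu\le\En(S).
\end{equation}
For an optimal shape, \eqref{eq:cal} also holds for every compactly supported $\mu\le\lambda$.
\end{proposition}

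\begin{proof}
For an optimal shape the inequality is trivial if $x\notin E$. So we may assume that a good curve ends at $x$. Remove the stopped curves from $T$, send the mass $\|\mu\|$ along that good curve, and add $S$. Before $S$ is added, the new multiplicity $\tilde\theta$ on $\Sigma$ is non-negative. By concavity and Fubini's theorem,
\[
\int_\Sigma\tilde\theta^\alpha-\En(T)\le\alpha\int_\Sigma\theta^{\alpha-1}(\tilde\theta-\theta)=\alpha\int\big(z(x)-z\big)\,d\mu .
\]
The final current has boundary $\partial T$, and \eqref{eq:cal} follows from minimality.

For the last assertion, remove only curves irrigating $\mu\res E$. The final current irrigates $\nu+\mu\res E^c\le\lambda$. By Theorem \ref{thm:psx} and the convexity of $M^{1+\beta/d}$, its energy is at least $\En(T)+\alpha z^\star\mu(E^c)$. This gives \eqref{eq:cal} again.
\end{proof}

If $x$ is a node and $S=T\res\Sigma_x$, the integral in \eqref{eq:cal} equals $\En(S)$. In this sense $\alpha\,{\rm d}z$ is a calibration up to the factor $\alpha$. If instead $S$ is a single segment, we obtain an estimate of the kind used in \cite{BS1}:
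\begin{equation}\label{eq:slope}
\alpha\big(z(q)-z(x)\big)\le|q-x|\,\varrho(q)^{-b}\qquad\text{for every node $q$ and every $x$.}
\end{equation}

The H\"older continuity of $z$ is known \cite{San,BS1,PSX}. We need the behaviour of the constant as $b\to0$.

\begin{lemma}\label{lem:holder}
There is $H=H(d,\alpha)\ge1$, with $H\le1+Cb$ if $b\le1/2$, such that
\[
|z(x)-z(y)|\le H|x-y|^\beta
\]
whenever $\nu=\lambda$ on $B(x,2|x-y|)$. For an optimal shape this holds for all $x,y$.
\end{lemma}

\begin{proof}
Suppose that $z(x)<\infty$. After a similarity, $y=0$ and $x=e_d$. Put $r_k=4^{-k}$ and $x^0=x\in Q_{r_0}$. Let $b\le1/2$. Given $x^k\in Q_{r_k}$, Proposition \ref{prop:cal} and Lemma \ref{lem:nets}(iii) provide $x^{k+1}\in Q_{r_{k+1}}$ with
\[
\alpha\big(z(x^{k+1})-z(x^k)\big)\le4^{(k+1)b}\big(x^k_d-x^{k+1}_d+Cbr_k\big)\le x^k_d-x^{k+1}_d+Cb\,2^{-k}.
\]
We sum over $k$ and use lower semicontinuity and $1/\alpha\le1+b$. This gives $z(y)\le z(x)+1+Cb$. If $b>1/2$, Lemma \ref{lem:nets}(i) bounds the $k$-th increment by $C_*r_k^\beta$, and $z(y)\le z(x)+C_*$. Since $z$ is finite $\nu$-almost everywhere, it is therefore finite at every point near which $\nu=\lambda$. We conclude by exchanging $x$ and $y$.
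\end{proof}

\subsection*{Large branches}
The next lemma is a scale-invariant relative of the interior regularity results in \cite{Xia2,BCM}. Its bound does not depend on the total mass.

\begin{lemma}\label{lem:trunks}
Let $\nu\le\lambda$ on $B(x,3R)$ and $\varepsilon>0$. The nodes in $B(x,R)$ with $\varrho\ge\varepsilon R$ are covered by $N(d,\alpha,\varepsilon)$ arcs of length at most $8R$.
\end{lemma}

\begin{proof}
Divide these nodes into chains. If two nodes of a chain of order $j$ are joined by an arc of length $\ell$, then \eqref{eq:dz} and \eqref{eq:slope} give $\alpha\ell\,2^{(j+1)(\alpha-1)}\le2R\,2^{j(\alpha-1)}$. Hence $\ell\le8R$, and it remains to count the chains.

Let $p_1,\dots,p_n\in B(x,R)$ be incomparable nodes with $M:=\sum\theta(p_i)\ge M_0:=2\lambda(B_{3R})$. We claim that some node $q\in\partial B(x,2R)$, downstream of one of them, has $\theta(q)\ge c_*M$. Indeed, let $\pi$ be the restriction of $\eta$ to the curves through some $p_i$ which end outside $B(x,3R)$. Then $\|\pi\|\ge M/2$. After $p_i$, let $q(\gamma)$ be the first point of $\gamma$ on $\partial B(x,2R)$, and stop $\gamma$ when it first reaches $\partial B(x,3R)$. Apply \eqref{eq:cal} and Lemma \ref{lem:nets}(i), starting from the point $p_i$ at which $z$ is smallest. We get
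\[
\alpha R\int\theta(q(\gamma))^{\alpha-1}\,d\pi\le C_*R\,\|\pi\|^\alpha,
\]
which proves the claim.

If there are $n$ chains of order $j$, then either $n2^j<M_0$ or, by the claim, $c_*n2^j<2^{j+1}$. Since $2^{j+1}>(\varepsilon R)^d$, the number $n$ is bounded in terms of $d,\alpha,\varepsilon$. So is the number of orders with $2^j<M_0$.

For each remaining order $j$, choose a node $p_j\in B(x,R)$ of that order. The claim gives $q_j\in\partial B(x,2R)$ downstream of $p_j$ with $\theta(q_j)\ge c_*2^j$. For two such orders $j<k$, apply \eqref{eq:slope} to the pairs $(q_j,q_k)$ and $(q_k,p_j)$:
\[
\alpha R\,2^{(j+1)(\alpha-1)}\le\alpha\big(z(q_j)-z(p_j)\big)\le|q_j-q_k|(c_*2^j)^{\alpha-1}+3R(c_*2^k)^{\alpha-1}.
\]
Thus $|q_j-q_k|\ge c_*R$ when $k-j\ge C_*$. This bounds the number of these orders.
\end{proof}

\begin{corollary}\label{cor:free}
Let $d\ge3$. There is $K_*\ge1$ with the following property. If $y\in W$ and $\nu\le\lambda$ on $B(y,6K_*r)$, then for some $x\in W\cap B(y,K_*r)$ all the nodes in $B(x,r)$ have $\varrho<K_*r$.
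\end{corollary}

\begin{proof}
Let $N=N(d,\alpha,1/2)$. The $r$-neighbourhood of the nodes in $B(y,2K_*r)$ with $\varrho\ge K_*r$ is covered by $17NK_*$ balls of radius $2r$. Since $d-1\ge2$, these do not cover $W\cap B(y,K_*r)$ if $K_*$ is large.
\end{proof}

\subsection*{The upper bound for basins}
We follow the scheme used for optimal shapes in \cite{PSX}, with the strict concavity of the cost in the role of their scaling law.

\begin{proposition}\label{prop:upper}
Let $\nu=\lambda$ on an open set $U$, and let $E$ be the basin of a node $p$. Then $\nu_p=\lambda\res E$ on $U$, and $\dim_H(\partial E\cap U)\le d-\beta$. Both $E$ and $E^c$ have positive measure in every neighbourhood of a point of $\partial E\cap U$.
\end{proposition}

\begin{proof}
Put $\Gamma:=\spt\nu_p\cap\spt(\nu-\nu_p)$, and fix a closed ball $B\subset U\setminus\{p\}$. In this proof $C',c'$ may depend on the plan, on $p$ and on $B$. For small $r$, let $x_1,\dots,x_N\in\Gamma\cap B$ be $2r$-separated.

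There are two types of curves: those which pass through $p$ and those which do not. For at least $N/2$ indices $i$, the same type delivers to $B(x_i,r)$ a measure $\mu_i$ of mass at least $\lambda(B_r)/2$. Let $m$ be the sum of these masses, so that $c'Nr^d\le m\le\|\nu\|$. For each such $i$, remove those curves, send their mass along one good curve of the other type ending in $B(x_i,r)$, and irrigate $\mu_i$ from there by Lemma \ref{lem:nets}(i). These last connections cost at most $C'r^\beta m$ in total.

Let $\theta+h$ be the new multiplicity on $\Sigma$, and put $\Psi(t):=1+\alpha t-(1+t)^\alpha$. This function is convex and $\Psi(t)\ge c'\min\{t^2,1\}$. By minimality and Lemma \ref{lem:holder},
\[
\int_\Sigma\theta^\alpha\,\Psi(h/\theta)\le\alpha\int_\Sigma\theta^{\alpha-1}h+C'r^\beta m\le C'r^\beta m .
\]
Only one type of curve meets $\Sigma_p$, and each modified curve of that type runs in $\Sigma_p$ for a length at least $c'$. Hence $|\int_{\Sigma_p}\theta^{\alpha-1}h|\ge c'm$. By Jensen's inequality for the measure $\theta^\alpha\cH^1\res\Sigma_p$, the left-hand side above is at least $c'm^2$. So $N\le C'r^{\beta-d}$, and $\dim_H(\Gamma\cap U)\le d-\beta$.

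In particular $\lambda(\Gamma\cap U)=0$. Therefore $\nu_p=\lambda\res E$ and $\nu-\nu_p=\lambda\res E^c$ on $U$. Since $E^c$ is open, $\Gamma\cap U=\partial E\cap U$, and the remaining statements follow.
\end{proof}

\section{Flat boundaries}\label{sec:flat}

\subsection*{Flat sequences}
In this section and the next, $d\ge3$.

\begin{definition}
Fix $d$ and $\alpha$. A \emph{flat sequence} consists of optimal plans $\eta_n$, with sources $o_n\to\infty$, and of sets $E_n$ converging to $\{x_d>0\}$ in $L^1_{\rm loc}(\R^d)$, of one of the following two types.
\begin{itemize}
\item[(B)] $E_n$ is the basin of a node $p_n\to\infty$, and $\nu_n=\lambda$ on $B_{R_n}$ with $R_n\to\infty$.
\item[(S)] $E_n$ is an optimal shape, irrigated by $\eta_n$.
\end{itemize}
\end{definition}

We drop the index $n$, and \emph{eventually} means for all large $n$. Lemma \ref{lem:holder} eventually applies on any fixed ball. For type (S) we also need the following facts.

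\begin{lemma}\label{lem:shape}
Every node $q$ of an optimal shape satisfies $\alpha(z^\star-z(q))\ge\ee\,\varrho(q)^\beta$. Moreover $\beta\ee\le C$, and an optimal shape of unit mass lies within distance $C$ of its source.
\end{lemma}

\begin{proof}
Let $m=\theta(q)$, and delete the curves through $q$. We save at least $\alpha mz(q)$ upstream of $q$, and at least $\ee m^{1+\beta/d}$ downstream. By Theorem \ref{thm:psx} and convexity, the total saving is at most $\alpha z^\star m$. This is the first assertion. Lemma \ref{lem:nets}(i), applied to $\lambda\res Q_1$, gives $\beta\ee\le C$. Finally, if the mass is $1$, by \eqref{eq:dz} every good curve has length at most
\[
\int_0^{z^\star}\Big(\frac{\alpha(z^\star-t)}{\ee}\Big)^{b/\beta}dt=\frac{\beta\ee}{\alpha}\Big(1+\frac\beta d\Big)^{1/\beta}\le C.\qedhere
\]
\end{proof}

Along a sequence of type (S), $z^\star-z$ vanishes outside $E$ and is uniformly H\"older continuous. With Lemma \ref{lem:shape}, this gives for all $R,\delta>0$:
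\begin{equation}\label{eq:typeS}
\begin{gathered}
z^\star-z\to0\ \text{ uniformly on }B_R\cap\{x_d\le0\};\\
\text{eventually, all nodes in $B_R$ with $\varrho\ge\delta$ lie in $\{x_d>0\}$.}
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:length}
There is an absolute constant $C_0\ge1$ such that, along every flat sequence and for all $R,\delta>0$, the following holds eventually. If $q\in B_R$ is a node with $\varrho(q)\le R$, then every good curve through $q$ has length at most $C_0\varrho(q)+\delta$ after $q$.
\end{lemma}

\begin{proof}
Call $\Lambda\ge1$ \emph{admissible} if the statement holds for the given sequence with $\Lambda$ in place of $C_0$. An arc of length $\ell$ which starts at $q$ and stays in a fixed ball satisfies $\ell\varrho(q)^{-b}\le H\ell^\beta$. Hence
\begin{equation}\label{eq:crude}
\ell\le H^{1/b}\varrho(q).
\end{equation}
If the ball is large enough, the curve cannot leave it. So $H^{1/b}$ is admissible, which settles the case $b\le1/2$.

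Let $b>1/2$. We show that if $\Lambda$ is admissible, then so is $C\sqrt\Lambda$. The lemma follows by iteration. Fix $R,\delta$ and put $\delta':=\delta H^{-1/b}$.

\step{Step 1: large nodes are dense.} Let $w$ be a node in a fixed ball with $\varrho(w)\ge\delta'$, and let $r$ lie in a fixed compact subset of $(0,\infty)$. We claim that eventually $\overline B(w,2r)$ contains a node with $\varrho\ge s_0r$, where $s_0:=c/\sqrt\Lambda$.

Eventually $\nu(B(w,r/2))\ge\lambda(B_{r/2})/4\ge(r/16)^d$; for type (S) we use \eqref{eq:typeS}. Consider the good curves ending in $B(w,r/2)$, and let $p_i$ be the points where they first meet $\overline B(w,r)$. These are incomparable nodes with $M:=\sum\theta(p_i)\ge(r/16)^d$. Admissibility gives $\varrho(p_i)\ge r/(4\Lambda)$.

Let $sr$ be the supremum of $\varrho$ on the nodes in $\overline B(w,2r)$, and let $x$ be a minimum point of $z$ in that ball. The last length $r$ of the arc leading to $p_i$ lies in the ball, so $z(p_i)-z(x)\ge r(sr)^{-b}$. Apply \eqref{eq:cal} and Lemma \ref{lem:nets}(ii) to $\sum\theta(p_i)\delta_{p_i}$, and divide by $Mr^\beta$. We obtain $s^{-b}\le C(\kappa^{-1}+\kappa\Lambda^b)$. The choice $\kappa=\Lambda^{-b/2}$ proves the claim, because $b>1/2$.

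\step{Step 2: length of the arcs.} Consider an arc downstream of $q$, from $x$ to $w$, on which $\max\{\delta',\rho/2\}\le\varrho\le\rho$. Suppose that its length $\ell$ is at least $\rho/s_0$. Put $r_j:=2^j\rho/s_0$, and choose $J\ge0$ with $r_J\le\ell<2r_J$. By \eqref{eq:crude}, Step 1 applies and gives nodes $w_j\in\overline B(w,2r_j)$ with $\varrho(w_j)\ge s_0r_j$, for $0\le j\le J$. Using \eqref{eq:slope} on the consecutive pairs of $w,w_0,\dots,w_J,x$, we get
\[
\ell\rho^{-b}\le z(w)-z(x)\le C(J+2)\,s_0^{-b}\ell^\beta .
\]
Thus $2^{J/2}\le(s_0\ell/\rho)^b\le C(J+2)$. Hence $J\le C$ and $\ell\le C\rho/s_0$.

Summing over $\rho=2^{-i}\varrho(q)$, the part of the curve after $q$ with $\varrho\ge\delta'$ has length at most $C\sqrt\Lambda\,\varrho(q)$. The rest has length at most $\delta$, by \eqref{eq:crude}.
\end{proof}

Put $c_0:=1/(4C_0)$. Taking $\delta=1/4$, we see that for each $R$, eventually, every good curve ending in $B_R$ satisfies
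\begin{equation}\label{eq:lower}
\varrho(\gamma[r])\ge2c_0r\qquad\text{for }1/2\le r\le R .
\end{equation}

\subsection*{The landscape function on a flat boundary}
We now show that, after a translation, $z$ is almost constant along $W$. When $\beta$ is small, the H\"older constant is large, and the useful statement concerns the nodes near $W$ rather than the points of $W$.

\begin{definition}
A flat sequence is \emph{level} if, for every $R$, the following holds eventually. If $b\le1/2$,
\begin{equation}\label{eq:L1}
|z(x)-z(0)|\le b\qquad\text{for all }x\in W\cap B_R .
\end{equation}
If $b>1/2$,
\begin{equation}\label{eq:L2}
z(q)-z(x)\le C_1\qquad\text{for all }x,q\in B_R\cap\{|x_d|\le2\}\text{ with }q\in\Sigma,\ \varrho(q)\ge c_0 .
\end{equation}
Here $C_1$ is the absolute constant produced by the next proof.
\end{definition}

\begin{proposition}\label{prop:level}
If there is a flat sequence, then there is a level one.
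\end{proposition}

\begin{proof}
\step{Step 1: optimal shapes.} A sequence of type (S) is already level. Indeed \eqref{eq:L1} follows from \eqref{eq:typeS}. For \eqref{eq:L2}, place an optimal shape of unit mass with its source at $x-Ce_d$, so that it lies in $\{x_d\le0\}$. Irrigate it from $x$ by a segment followed by its own network. Then \eqref{eq:cal} and \eqref{eq:typeS} eventually give $\alpha(z^\star-z(x))\le\ee+C$. On the other hand, by Lemma \ref{lem:shape},
\[
\alpha(z^\star-z(q))\ge\ee c_0^\beta\ge\ee-\beta\ee\log(1/c_0)\ge\ee-C .
\]
Subtracting, we obtain \eqref{eq:L2}.

\step{Step 2: reduction for basins.} Let the sequence be of type (B), with any $b$, and fix $R\ge1$. We shall prove that eventually \eqref{eq:L2} holds in a ball $B(y,R)$, where $y\in W$ is bounded independently of $n$. A diagonal argument then gives a flat sequence of translates which satisfies \eqref{eq:L2} for every $R$.

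This also suffices when $b\le1/2$. By \eqref{eq:lower}, every point of $W\cap B_R$ is within distance $1/2$ of a node with $\varrho\ge c_0$. So the oscillation of $z$ on $W\cap B_R$ is eventually at most $C_1+H$, for every $R$. A fixed contraction of the sequence gives \eqref{eq:L1}.

\step{Step 3: choice of the test points.} Let $S$ be a large radius, depending on $d,\alpha,R$. By Corollary \ref{cor:free}, after a bounded translation along $W$, all nodes in $B_S$ have $\varrho<K_*S$. By Lemma \ref{lem:length}, the curves which meet $B_S$ end in $B_{C_*S}$, so their mass is at most $C_*S^d$. Since $z$ increases along good curves, Lemma \ref{lem:holder} gives
\begin{equation}\label{eq:local}
\int_{\gamma\cap B_S}\theta^{\alpha-1}\le C_*S^\beta\ \text{ for good }\gamma,\qquad\text{hence}\qquad\int_{\Sigma\cap B_S}\theta^\alpha\le C_*S^{d+\beta}.
\end{equation}
Using Corollary \ref{cor:free} again, choose $N\ge c_*(S/R)^{d-1}$ points $y_i\in W\cap B_{S/4}$ such that $\varrho<2K_*R$ on the nodes in each $B(y_i,2R)$. By Lemma \ref{lem:length}, we can take them so far apart that no good curve meets two of these balls.

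Let $G$ be a finite $1$-net of $W\cap B_R$. For $g\in G$, both $E$ and $E^c$ eventually have positive measure in $B(y_i+g,1/2)$. By Proposition \ref{prop:upper}, a good curve through $p$ and a good curve avoiding $p$ end there. Let $q_i^+(g)\in\Sigma_p$ and $q_i^-(g)\notin\Sigma_p$ be their points $\gamma[1/2]$. Both lie in $B(y_i+g,1)$ and have $\varrho\ge c_0$. We claim that, for some $i$,
\begin{equation}\label{eq:match}
z(q_i^+(g))-z(q_i^-(g'))\le C_2:=3+4/c_0\qquad\text{for all }g,g'\in G .
\end{equation}
This gives \eqref{eq:L2} in $B(y_i,R)$. Indeed, we can choose $g,g'$ with $|q-q_i^+(g)|\le4$ and $|q_i^-(g')-x|\le4$, and apply \eqref{eq:slope} twice.

\step{Step 4: sliding the basin.} If the claim is false, one pair $(g,g')$ violates \eqref{eq:match} for all $i$ in a set $I$ with $\#I\ge N/(\#G)^2$. Write $q_i^+=q_i^+(g)$, $q_i^-=q_i^-(g')$ and $h:=g'-g$. Choose a unit vector $k\in W$ orthogonal to $h$, and $\chi\in C_c^\infty(B_1)$ with $\chi=1$ on $B_{1/2}$. Put
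\[
\psi(x):=\chi(x/S)\,k\cdot x,\qquad\xi:=(k\cdot\nabla\psi)\,h-(h\cdot\nabla\psi)\,k .
\]
The field $\xi$ is horizontal, divergence free, supported in $B_S$ and equal to $h$ on $B_{S/2}$. Its flows $\Phi_\pm$ at the times $\pm1$ preserve $\lambda$ and $x_d$, and they fix $p$. Moreover $|D\xi|\le C_*R/S$ and $|D\Phi_\pm-{\rm Id}\mp D\xi|\le C_*R^2/S^2$. Let $w_\pm:=|\partial_\tau\Phi_\pm|$ on $\Sigma_p$ and $w_\pm:=1$ on $\Sigma\setminus\Sigma_p$. Then $w_\pm=1$ outside $B_S$, and
\begin{equation}\label{eq:w}
|w_\pm-1|\le C_*R/S,\qquad w_++w_-\le2+C_*R^2/S^2 .
\end{equation}

Put $m:=c_0^d$. For each $i\in I$, subtract the mass $m$ along the arc leading to $q_i^+$, and add it along the arc leading to $q_i^-$. The resulting current $\tilde T$ has non-negative multiplicity, because the nodes $q_i^+$ are incomparable. Define
\begin{align*}
T_-&:=(\Phi_-)_\sharp(T\res\Sigma_p)+T\res(\Sigma\setminus\Sigma_p),\\
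T_+&:=(\Phi_+)_\sharp(\tilde T\res\Sigma_p)+\tilde T\res(\Sigma\setminus\Sigma_p)+m\sum_{i\in I}\cur{\sigma(q_i^-,q_i^++h)}.
\end{align*}
Since $\Phi_+(q_i^+)=q_i^++h$, we have $\partial T_\pm-\partial T=(\Phi_\pm)_\sharp\nu_p-\nu_p$. This measure is supported in $\overline B_S$. Its total variation tends to $0$ as $n\to\infty$, because $\Phi_\pm$ preserves $\lambda\res\{x_d>0\}$. By Lemma \ref{lem:nets}(i) and minimality, $\En(T_\pm)\ge\En(T)-o(1)$.

Clearly $\En(T_-)\le\int\theta^\alpha w_-$. If $S$ is large, \eqref{eq:local} and \eqref{eq:w} show that the integral of $\theta^{\alpha-1}w_+$ along the arc leading to $q_i^+$ is at least $z(q_i^+)-1$. The added segments have length at most $2$, and $m^{\alpha-1}\le1/c_0$. By concavity,
\[
\En(T_+)\le\int\theta^\alpha w_+-m\,\#I\,\big(\alpha(C_2-1)-2/c_0\big)\le\int\theta^\alpha w_+-m\,\#I .
\]
We add the two estimates and use \eqref{eq:local} and \eqref{eq:w}:
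\[
c_*(\#G)^{-2}(S/R)^{d-1}\le m\,\#I\le C_*R^2S^{d-2+\beta}+o(1).
\]
Since $\beta<1$, this is false if first $S$ and then $n$ are large.
\end{proof}

\section{A better network near a flat boundary}\label{sec:comp}

\subsection*{Counting the large branches}
Consider a level flat sequence. If $b\le1/2$, put $u:=z(0)-z$. On any fixed ball, eventually,
\begin{equation}\label{eq:u}
|u(x)|\le H|x_d|^\beta+b .
\end{equation}
For $A,R>0$ define
\[
F_A:=\begin{cases}
\big\{X\in D_R\times[-\frac12,\frac12]:\ u(X)\ge|X_d|-Ab\big\}&\text{if }b\le1/2,\\[2pt]
D_R\times[-\frac12,\frac12]&\text{if }b>1/2 .
\end{cases}
\]
The next lemma shows that \eqref{eq:lower} is sharp for most curves ending in $F_A$.

\begin{lemma}\label{lem:count}
For every $A$ there is $K\ge2$, depending only on $A$, with the following property. Let $r\ge1$, and let $R$ be large in terms of $d,\alpha,A,r$. Consider the good curves which end in $F_A$ and have $\varrho(\gamma[r])>Kr$. Eventually, the projections $X'$ of their endpoints lie in a set of $\ar$-measure at most $2^{-d}\ar(D_R)$.
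\end{lemma}

\begin{proof}
Divide the nodes $\gamma[r]$ of these curves into chains. For the order $j$ write $\rho=\rho_j:=2^{j/d}$, so that $\rho\le\varrho<2\rho$ and $\rho>Kr/2\ge r$. Constants $C_A$ depend only on $A$.

By Lemma \ref{lem:trunks}, the nodes with $\rho>R/d$ lie on $C_*$ arcs of length at most $16R$. The corresponding points $X'$ therefore lie in a set of measure $C(d,\alpha,r)R$. This is at most $2^{-d-1}\ar(D_R)$ for large $R$, since $d\ge3$.

Now let $\rho\le R/d$. Representatives of distinct chains of order $j$ carry disjoint families of curves, each of mass at least $\rho^d$. By Lemma \ref{lem:length}, these curves end in $D_{R+C\rho}\times[-C\rho,C\rho]$. As $(1+C/d)^{d-1}\le\exp C$, there are at most $C\rho^{1-d}\ar(D_R)$ chains of order $j$. We claim that the points $X'$ associated with one chain lie in a set of measure at most
\begin{equation}\label{eq:shadow}
(C_A\,\rho r)^{(d-1)/2}.
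\end{equation}

If $b>1/2$, the chain lies on an arc of length $C\rho$, by Lemma \ref{lem:length}. The endpoints are then covered by $C\rho/r$ balls of radius $2r$. Their projection has measure at most $(C\rho/r)(3r)^{d-1}$, which gives \eqref{eq:shadow}.

If $b\le1/2$, take two curves associated with the chain, and let $y$ be the more upstream of their two points $\gamma[r]$. Then $y$ lies on both curves and $|y_d|\le r+1/2$. Let $X$ be either endpoint, $\ell$ the length of the arc from $y$ to $X$, and $\Delta:=|y_d-X_d|\le2r$. By \eqref{eq:bern}, $|y_d|^\beta\le r^{-b}(|y_d|+br)$. Hence \eqref{eq:u} and the definition of $F_A$ give
\[
\ell(2\rho)^{-b}\le u(y)-u(X)\le H|y_d|^\beta-|X_d|+(A+1)b\le r^{-b}(\Delta+C_Abr).
\]
With $t:=2\rho/r\ge1$ we have $t^{2b}\le\min\{t,1+2bt\}$. Therefore
\[
|X'-y'|^2\le\ell^2-\Delta^2\le t^{2b}(\Delta^2+C_Abr^2)-\Delta^2\le C_A\,b\rho r .
\]
So the points $X'$ form a set of diameter at most $2(C_Ab\rho r)^{1/2}$, and \eqref{eq:shadow} follows from the normalization of $\ar$.

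Altogether, these chains account for a measure at most
\[
C\,\ar(D_R)\sum_{\rho_j>Kr/2}(C_Ar/\rho_j)^{(d-1)/2}\le C\,(2C_A/K)^{(d-1)/2}\,\ar(D_R),
\]
because the series is geometric with ratio at most $2^{-1/3}$. If $K$ is large in terms of $A$, this is at most $2^{-d-1}\ar(D_R)$ for all $d\ge3$.
\end{proof}

\subsection*{Construction of the competitor}

\begin{theorem}\label{thm:noflat}
There is an absolute constant $d_0\ge3$ such that, for $d\ge d_0$ and $\alpha\in(1-1/d,1)$, there is no flat sequence.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:level}, it suffices to exclude level sequences. We shall choose absolute constants $A$, $K$, $r_1$, $L$ and $d_0$, in this order. The radius $R$ is large in terms of $d$ and $\alpha$, and finally $n$ is large.

\step{Step 1: the set $F_A$ is large.} We show that $\nu(F_A)\ge\ar(D_R)/4$ for an absolute $A$. If $b>1/2$, this follows from flatness. Let $b\le1/2$.

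By \eqref{eq:u}, the layer $D_R\times(0,b^2]$ is contained in $F_{A_0}$ for an absolute $A_0$. For all $x'\in D_R$ outside a set of measure $o(1)$, some good curve ends at a point $X\in\{x'\}\times(0,b^2]$. Apply Lemma \ref{lem:count} with $A_0$ and $r=1$. For a set of $x'$ of measure at least $\frac34\ar(D_R)$, the node $y:=\gamma[1]$ of such a curve has $\varrho(y)\le C$. Then
\[
1-Cb\le u(X)+C^{-b}\le u(y)\le|y_d|+Cb .
\]
Let $Y=(x',\pm t)$, with $0<t\le1/2$, lie on the same side of $W$ as $y$ (on either side if $y_d=0$). Since $|y-(x',0)|\le1+b$,
\[
|y-Y|^2\le(1+b)^2-2|y_d|t+t^2\le(1-t)^2+Cb .
\]
Thus $|y-Y|\le1-t+Cb$, and $u(Y)\ge u(y)-H|y-Y|^\beta\ge t-Ab$ for an absolute $A$. These points $Y$ belong to $F_A$ and fill a volume at least $\frac38\ar(D_R)$. For type (S) they lie in $\{x_d>0\}$, by \eqref{eq:lower} and \eqref{eq:typeS}. In both cases the claim follows.

\step{Step 2: regular curves cross a slab.} Let $K$ correspond to $A$ in Lemma \ref{lem:count}, and let $L$ be a power of $2$. Call a good curve \emph{regular} if it ends in $F_A$ and
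\[
\varrho(\gamma[r])\le Kr\qquad\text{for }r=1,2,4,\dots,2L .
\]
If $d$ is large in terms of $L$, Step 1 and Lemma \ref{lem:count} show that the regular curves have mass at least $\ar(D_R)/8$.

We claim that there is an absolute power of two $r_1$ with the following property. If $L\ge r_1$, every regular curve contains, between $\gamma[r_1]$ and $\gamma[1/2]$, an arc of length at most $1+Cb$ which joins $\{|x_d|=2\}$ to $\{|x_d|=1\}$ inside $\{1\le|x_d|\le2\}$. The constant $C$ does not depend on $L$. Put $y:=\gamma[r_1]$, and notice that $\gamma[1/2]\in\{|x_d|\le1\}$.

If $b>1/2$, regularity and \eqref{eq:dz} give
\[
z(\gamma[1/2])-z(y)\ge\sum_{1\le2^i\le r_1}2^{i-1}(K2^i)^{-b}\ge\frac{\log_2r_1}{2K}.
\]
For large $r_1$ this exceeds $C_1$, so $|y_d|>2$ by \eqref{eq:lower} and \eqref{eq:L2}. The crossing arc has length at most $r_1\le1+2r_1b$.

If $b\le1/2$ and $X$ is the endpoint, then
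\[
r_1(Kr_1)^{-b}\le u(y)-u(X)\le H|y_d|^\beta-|X_d|+(A+1)b .
\]
The left-hand side is at least $\sqrt{r_1}/K$, so again $|y_d|>2$ for large $r_1$. Once $r_1$ is fixed, the same inequality gives $r_1\le|y_d|-|X_d|+Cb$. Hence, on every subarc between $y$ and $X$, the length exceeds the decrease of $|x_d|$ by at most $Cb$. This proves the claim.

\step{Step 3: choice of a subtree.} On each regular curve take the node $\gamma(s)$ with $s$ an integer and $L\le\ell(\gamma)-s<L+1$. By \eqref{eq:lower} and regularity, $2c_0L\le\varrho(\gamma(s))\le2KL$. There are finitely many such nodes. Indeed, those with the same $s$ are incomparable, and $s\le\|\nu\|^{1-\alpha}z(\gamma(s))$ is bounded.

Keep only the most upstream of these nodes. They are incomparable, and every regular curve passes through one of them no later than $\gamma[L]$. By Lemma \ref{lem:length}, all the curves through them end in $D_{R+CL}\times[-CL,CL]$, whose volume is at most $CL\,\ar(D_R)$. Hence, for one of these nodes $q$, the regular curves through $q$ have a mass $M$ with
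\begin{equation}\label{eq:k}
1\le k:=\theta(q)/M\le CL .
\end{equation}

Restrict each of these curves to its part between $q$ and $\gamma[1/2]$. Their superposition is a current $S_0$ with multiplicity $\theta_0\le\theta$ and boundary $\mu-M\delta_q$. The measure $\mu$ is removable and is supported in $\{|x_d|\le1\}$. The set $\{\theta_0>0\}$ is contained in $\Sigma_q$, and $\varrho\ge c_0$ on it. Every good curve through $q$ has length at most $CL$ after $q$. By Fubini's theorem,
\[
J:=\int\big(z-z(q)\big)\,d\mu=\int\theta_0\theta^{\alpha-1}\le CLM,\qquad\int_{\{\theta_0>0\}}\theta^\alpha\le CL\,\theta(q)=CLkM .
\]
Young's inequality gives $\theta_0^\alpha\le\alpha k^{1-\alpha}\theta_0\theta^{\alpha-1}+(1-\alpha)k^{-\alpha}\theta^\alpha$. We integrate it over $\{\theta_0>0\}$ and use \eqref{eq:bern} and \eqref{eq:k}:
\begin{equation}\label{eq:defect}
\En(S_0)-\alpha J\le CLM\,(k^{1-\alpha}-\alpha)\le CLM\,(1-\alpha)k\le CL^2M\,\frac bd .
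\end{equation}
Thus $S_0$ is almost calibrated.

\step{Step 4: compression.} Let $\varphi:\R\to\R$ be odd and piecewise linear, with $\varphi'=1/2$ for $1<|t|<2$ and $\varphi'=1$ elsewhere. Put $\Phi(x):=(x',\varphi(x_d))$. This map fixes $\spt\mu$ and moves no point by more than $1/2$. The competitor is
\[
S_1:=M\cur{\sigma(q,\Phi(q))}+\Phi_\sharp S_0,\qquad\partial S_1=\partial S_0 .
\]
Let $w:=|\partial_\tau\Phi|\le1$. In the compressed slabs,
\[
1-w=1-\sqrt{1-\tfrac34\tau_d^2}\ge\tfrac12|\tau_d|^3,
\]
because $t^4-4t+3\ge0$. On the crossing arc of Step 2 we have $\int|\tau_d|\ge1$ and $\varrho\le Kr_1$. By H\"older's inequality, the integral of $\theta^{\alpha-1}(1-w)$ over that arc is at least
\[
\tfrac12(Kr_1)^{-b}(1+Cb)^{-2}\ge\tfrac12\exp(-C_3b),
\]
where $C_3$ is absolute and does not depend on $L$. Since $\theta_0^\alpha\ge\theta_0\theta^{\alpha-1}$, we obtain
\begin{equation}\label{eq:gain}
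\En(S_1)\le\tfrac12M^\alpha+\En(S_0)-\int\theta_0\theta^{\alpha-1}(1-w)\le\En(S_0)-\tfrac M2\big(\exp(-C_3b)-M^{\alpha-1}\big).
\end{equation}

\step{Step 5: conclusion.} Proposition \ref{prop:cal} gives $\alpha J\le\En(S_1)$. With \eqref{eq:defect} and \eqref{eq:gain}, this yields
\[
\exp(-C_3b)-M^{\alpha-1}\le CL^2\,b/d .
\]
Fix $L\ge r_1$ with $c_0L\ge\exp(C_3+1)$. If $d$ is large, then $k^{1/d}\le2$ by \eqref{eq:k}, and so
\[
M^{\alpha-1}=\big(k^{1/d}/\varrho(q)\big)^b\le(c_0L)^{-b}\le\exp\big(-(C_3+1)b\big).
\]
As $1-\exp(-b)\ge b/2$, we get $\frac b2\exp(-C_3)\le CL^2b/d$. The factor $b$ cancels, and $d$ is bounded by an absolute constant.
\end{proof}

\section{The dimension of the boundary}\label{sec:dim}

\subsection*{Sets without flat pieces}
The principle that uniformly non-flat sets have excess dimension is due to Bishop and Jones \cite{BJ} for planar continua, and to David \cite{Dav} in general, under a non-degeneracy condition. We have not established such a condition for our sets, so we prove a version for boundaries which does not need one. Cubes are open and parallel to the axes. A cube $P$ is \emph{balanced} for $E$ if $|E\cap P|=|P|/2$, where $|\cdot|$ is the Lebesgue measure.

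\begin{lemma}\label{lem:dim}
Let $P_n$ be balanced for a measurable set $E_n$, and let $\cH^{s_n}(\partial E_n\cap\overline P_n)=0$, where $s_n\in(d-1,d)$ and $s_n\to d-1$. Then, along a subsequence, there are $x_n\in P_n$ and $0<t_n\le{\rm side}(P_n)$ such that $(E_n-x_n)/t_n$ converges in $L^1_{\rm loc}$ to a half-space whose boundary contains $0$.
\end{lemma}

\begin{proof}
\step{Step 1: choice of a cube.} Fix $n\ge3$ and write $s=s_n$. Cover $\partial E_n\cap\overline P_n$ by finitely many cubes $O_i$ of sides $r_i$, with $\sum r_i^s\le{\rm side}(P_n)^s/n$. Every balanced cube $P\subset P_n$ meets some $O_i$. Call $P$ \emph{large} if all the $O_i$ that it meets are smaller than $P$, and in that case put
\[
\omega(P):={\rm side}(P)^{-s}\sum_{O_i\cap P\ne\emptyset}r_i^s .
\]
The cube $P_n$ is large, and $0<\inf\omega\le1/n$. Choose a large balanced cube $P^*$ with $\omega(P^*)\le2\inf\omega$, and rescale so that $P^*=(0,1)^d$.

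Let $P^k\subset P^*$ be large balanced cubes whose concentric triples are disjoint. Each $O_i$ meets at most one of them, so $\sum{\rm side}(P^k)^s\omega(P^k)\le\omega(P^*)$. Therefore
\begin{equation}\label{eq:pack}
\sum_k{\rm side}(P^k)^s\le2 .
\end{equation}
The $O_i$ which meet $P^*$ satisfy $\sum r_i^s\le2/n$. So the balanced cubes in $P^*$ which are not large have side at most $(2/n)^{1/d}$. They lie in the union of the triples of these $O_i$, which has measure at most $2\cdot3^d/n$.

\step{Step 2: compactness.} Choose $h=h_n\to0$ so slowly that $h>(2/n)^{1/d}$ and $h^{d-1-s}\le2$. Let $f(x)$ be the density of $E_n$ in the cube of side $h$ centred at $x$. Consider the closed cells of the grid $h\mathbb Z^d$ which lie in $[h,1-h]^d$. Let $G_n$ be the union of those on which $f>1/2$.

By \eqref{eq:pack}, $f$ takes the value $1/2$ in at most $C_*h^{-s}$ cells. Every cell outside $G_n$ which is adjacent to $G_n$ is of this kind. Hence $G_n$ has perimeter at most $C_*$.

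On each of the other cells, $f-1/2$ has constant sign. By the Lebesgue density theorem and continuity, almost every point of $E_n\triangle G_n$ in such a cell is the centre of a balanced cube of side less than $h$. By Vitali's covering lemma and \eqref{eq:pack}, the centres of the large ones fill a measure at most $C_*h^{d-s}$. The others were bounded in Step 1. Thus $|(E_n\triangle G_n)\cap P^*|\to0$.

By compactness in $BV$, a subsequence of the rescaled sets $E_n$ converges in $L^1(P^*)$ to a set of finite perimeter and volume $1/2$. Its reduced boundary contains a point of $P^*$. By De Giorgi's theorem \cite[Theorem 3.59]{AFP}, the blow-ups at this point converge in $L^1_{\rm loc}$ to a half-space. A diagonal argument concludes the proof.
\end{proof}

\subsection*{The main theorem}

\begin{theorem}\label{thm:main}
There is an absolute constant $d_0$ such that, for every $d\ge d_0$ and every $\alpha\in(1-1/d,1)$, there is $\delta=\delta(d,\alpha)>0$ with the following property. Let $E$ be either
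\begin{itemize}
\item[(1)] a basin of an optimal plan whose target measure is a positive multiple of the Lebesgue measure on an open set $U$, or
\item[(2)] an optimal shape, in which case we put $U=\R^d$.
\end{itemize}
Then, for every open set $V\subset U$ which meets $\partial E$,
\[
d-1+\delta\le\dim_H(\partial E\cap V)\le d-\beta .
\]
In particular, this dimension is not an integer.
\end{theorem}

\begin{proof}
The upper bound is contained in Proposition \ref{prop:upper} and Theorem \ref{thm:psx}. For the lower bound we may assume that $V$ is a ball.

Both $E$ and $E^c$ have positive measure in $V$. In case (1) this is part of Proposition \ref{prop:upper}. In case (2) the set $E^c$ is open, and every point of $\partial E$ is the endpoint of a good curve. The earlier points of that curve belong to the open set $\{z<z^\star\}\subset E$.

Join a density point of $E$ to a density point of $E^c$ by a path in $V$ which avoids the source and, in case (1), the node $p$ defining the basin. By continuity, there are arbitrarily small balanced cubes centred on this path.

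Suppose that no $\delta$ works. Then there are sets $E_n$, all of the same kind, and balanced cubes $P_n$ as in Lemma \ref{lem:dim}. We may choose $P_n$ so that its distance from the source, from $p$ and from $U^c$ is at least $n\,{\rm side}(P_n)$. After a rotation, the rescalings given by that lemma form a flat sequence. This contradicts Theorem \ref{thm:noflat}.
\end{proof}

\begin{remark}
If $U$ is connected and $\nu=\lambda\res U$, the basin of every node which does not carry the whole mass has boundary points in $U$, by Proposition \ref{prop:upper}. If the basins $E,E'$ of two incomparable nodes cover a ball $V\subset U$ and both meet it, then $E\cap E'\cap V=\partial E\cap V\neq\emptyset$. So the interface between these adjacent basins has non-integer dimension.
\end{remark}

\begin{remark}
Only Theorem \ref{thm:noflat} requires $d$ to be large. The upper bound holds for all $d\ge2$. For $d\ge3$, the lower bound holds for every pair $(d,\alpha)$ which admits no level flat sequence. Our competitor must pay for separating the subtree from the rest of the flow, as measured by \eqref{eq:defect}, and in low dimension we cannot show that the gain \eqref{eq:gain} exceeds this price. The conjectures remain open there, in particular in the plane.
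\end{remark}

\end{document}
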